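\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\artanh}{artanh}

\title{Fair Coin Flipping Beyond Majority:\\ A Sharp Threshold in the Number of Parties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many parties can flip a coin in $r$ rounds with bias $o(1/\sqrt r)$ when all but one of them may be corrupted. Such protocols were known for up to $\frac12\log\log r$ parties and were excluded, up to logarithmic factors, for $r^{\Omega(1)}$ parties. We show that the threshold is $\log_2 r$, up to an additive $O(\log\log r)$. Above it, every protocol admits an efficient attack with bias $\Omega(1/\sqrt r)$, with no logarithmic loss. Below it, under standard cryptographic assumptions, we construct an $n$-party protocol with bias $\widetilde O(2^{n/2}/r)$. The attack rests on a Fourier expansion of the outputs that the subsets of parties would produce after an abort, and on a pathwise inequality that compares adjacent Fourier levels. The protocol replaces each withheld vote by a noisy unbiased estimate, so that repeated aborts cause only second-order errors.
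\end{abstract}

\section{Introduction}

Parties who need a common random bit, and who do not trust each other, must pay for fairness with time. Bidders breaking a tie, observers drawing an audit sample, and validators selecting a leader all face the same difficulty. Whoever speaks last sees the result first and can walk away if it is unwelcome. The others must still produce an outcome, so walking away changes its distribution. Spreading the decision over many rounds limits what a single departure can achieve.

The classical way to do so is to flip $r$ coins and take their majority \citep{ABCGM,Cleve}. Each abort then shifts the outcome by about $1/\sqrt r$. Cryptography can do much better for two parties, who can reach the optimal bias $\Theta(1/r)$ \citep{MNS}. How large can a group be before this advantage disappears?

Three features of the problem make the question difficult. First, no majority can be trusted, and a single honest party must be protected against all the others. Second, parties may leave one after another, so any subset may have to finish the protocol alone. Third, the adversary is computationally bounded. An impossibility result must therefore exhibit an efficient attack that works whatever cryptography the protocol uses.

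Earlier results leave a wide gap. \citet{BHLT} beat $1/\sqrt r$ for $n\le\frac12\log\log r$ parties and list larger $n$ as an open problem. \citet{BHMO} show that a bias of $1/\sqrt r$, up to logarithmic factors, is unavoidable for $n=r^{\Omega(1)}$. In this paper, we show that the transition occurs at
\[
n=\log_2 r\pm O(\log\log r).
\]

Our main result is the attack. Once $\binom{n}{\lfloor n/2\rfloor}$ exceeds a constant multiple of $r$, every protocol can be biased by $\Omega(1/\sqrt r)$ by an efficient adversary whose only deviation is to stop sending messages. Each subset of parties implicitly holds a backup output. The adversary can read the backups of the subsets that exclude the honest party, and can impose the backup of any subset that includes it. We show that fairness forces the noise in these $2^n$ backups to cancel almost as if they were uncorrelated. Their average then reveals the outcome precisely enough to time an abort.

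We then show that about $2^n$ noisy signals are all that a protocol needs to reveal. Our protocol discloses a secret coin through weakly informative public votes and gives each subset one noisy copy of each vote. If a vote is withheld, the survivors use their copy to correct their coin to first order. For $n\le\log_2r$ the bias is $\widetilde O(2^{n/2}/r)$, which crosses $1/\sqrt r$ where the attack begins to apply.

Section~\ref{sec:lit} discusses earlier work and Section~\ref{sec:model} sets out the model. Section~\ref{sec:protocol} presents the protocol and Section~\ref{sec:attack} the attack. Section~\ref{sec:conclusion} describes what remains open. All proofs are in the appendix.

\section{Related Literature}
\label{sec:lit}

We draw on three lines of work: constructions of fair protocols, attacks on them, and pathwise martingale inequalities.

The first begins with \citet{Blum} and with the majority protocol of \citet{ABCGM}, whose bias is $O(n/\sqrt r)$. \citet{MNS} obtain bias $O(1/r)$ for two parties. For constant $n$, \citet{BOO} extend this to fewer than $2n/3$ corruptions, and \citet{AO} to fewer than $3n/4$ with a polylogarithmic loss. Against any number of corruptions, \citet{HT} obtain $O(\log^3r/r)$ for three parties, and \citet{BHLT} obtain
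\[
O\bigl(n^42^n\sqrt{\log r}\;r^{-1/2-1/(2^{n-1}-2)}\bigr)\qquad\text{for } n\le\tfrac12\log\log r .
\]
From the last two papers we take the design in which subsets receive noisy defenses before a vote is opened, and the observation that the damage done by such a defense is quadratic in the size of the vote. Our recovery from an abort is different. In \citet{BHLT}, each level of recovery worsens the exponent of $r$, whereas in our protocol the losses add.

The second line concerns impossibility. \citet{Cleve} introduced attacks based on backup outputs and proved the bound $\Omega(1/r)$. A bias of $\Omega(1/\sqrt r)$ is unavoidable against unbounded adversaries \citep{CI} and for black-box constructions from one-way functions \citep{MW}. Closest to our attack is that of \citet{BHMO}, who obtain bias $\Omega(1/(\sqrt r\log^kr))$ whenever $\binom nk\ge r\log^{2k}r$. The idea of averaging the backups of many subsets is theirs. Their condition requires more than $\log^2r$ parties, and their bound loses a logarithm for each member of a subset. To reach $\log_2r$ parties we must use subsets of size about $n/2$, where even a constant loss per member would be too much. Protocols that rely on timing assumptions, such as that of \citet{BCDG}, lie outside the model considered here.

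The third line supplies our analytic tools. Lemma~\ref{lem:pathwise} below is a deterministic relative of the inequality of \citet{Stein} for sequences of conditional expectations. Replacing a martingale inequality by one that holds on every path, at the price of an explicit online term, follows \citet{BS} and \citet{RS}. For us the online term is the adversary's strategy, which is why the attack is efficient. We combine several exponents by infimal convolution, as in interpolation theory \citep{BL}.

\section{Model}
\label{sec:model}

There are $n\ge2$ parties, indexed by $[n]=\{1,\dots,n\}$. They have independent random tapes and no trusted setup, and they communicate for $r$ synchronous rounds over private channels and a broadcast channel.

\subsection{Protocols and Bias}

An adversary corrupts a proper subset of the parties before the execution starts. It is \emph{rushing}: in each round it receives the honest parties' messages before sending its own. It is \emph{fail-stop} if its only deviation is to make parties fall silent. Efficiency means polynomial time in a security parameter $\kappa$, and $r$ is at most polynomial in $\kappa$.

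In a \emph{coin-flipping protocol}, the honest parties always output a common value in $\{-1,1\}$. When all parties are honest, this output $W$ is uniform. The \emph{bias} of an adversary is the absolute value of the expected honest output under its attack.

Throughout, $|x|$ and $\ip xy$ denote the Euclidean norm and inner product. Implicit constants are absolute, and $\widetilde O$ hides powers of $\log r$.

\subsection{Backup Values}

Fix the random tapes. For a nonempty $J\subseteq[n]$ and $0\le i\le r$, the \emph{backup value} $Y_i^J$ is the common output of the parties in $J$ when everyone follows the protocol through round $i$ and the parties outside $J$ are silent afterwards. Thus $Y_r^J=W$. We write $Y^J=(Y_0^J,\dots,Y_r^J)$ and set $Y^\emptyset=0$.

Suppose that $h$ is the only honest party. After receiving its round-$i$ messages, the adversary can compute $Y_j^J$ for all $j\le i$ and $J\not\ni h$ by simulation. For any $J\ni h$, it can also make $h$ output $Y^J_{i-1}$ or $Y^J_i$, by silencing the parties outside $J$ before or after they send their round-$i$ messages.

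An \emph{$h$-test with budget $K$} is a family of real weights $\varphi_i^J$, for $0\le i\le r$ and $J\ni h$, with two properties. Each $\varphi_i^J$ is a function of $(Y_j^{J'}:j\le i,\ J'\not\ni h)$, and $\sum_{i,J}|\varphi_i^J|\le K$ in every execution.

\begin{lemma}
\label{lem:test}
Every $h$-test with budget $K$ defines two fail-stop adversaries. If both have bias at most $\beta$, then
\[
\Bigl|\E\sum_{i,J}\varphi_i^J\,(Y_i^J-W)\Bigr|\le 2\beta K .
\]
The same holds with $Y_{i-1}^J$ in place of $Y_i^J$, if the sum is over $i\ge1$. The adversaries need only compute the backup values available to them and the weights.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:test}.
\end{proof}

The budget expresses the fact that the adversary aborts only once. It may spread this opportunity over rounds and subsets in any adaptive way.

\section{A Protocol Below the Threshold}
\label{sec:protocol}

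We use the same cryptographic tool as earlier protocols. A computation is \emph{secure with identifiable abort} if it emulates a trusted party with one exception. After seeing its own outputs, the adversary may withhold everyone else's, in which case all honest parties learn the identity of one corrupted party.

\begin{assumption}
\label{ass:mpc}
One-way functions exist, and every efficiently computable multiparty functionality has a constant-round protocol that is secure with identifiable abort against any number of corruptions.
\end{assumption}

\citet{BHLT}, following \citet{BOO}, base this tool on oblivious transfer. See \citet{CRSW} for a round-optimal construction.

Let $m$ be odd, and let $\varepsilon$ be a power of $\frac12$ with
\begin{equation}
\label{eq:eps}
2(n+\ln m)\le m\varepsilon^2\le 8(n+\ln m).
\end{equation}
We will take $m=\Theta(r)$ and $n\le\log_2r$, so that $n\varepsilon\le\frac14$ for large $r$. Put $\rho=2n\varepsilon$ and $\lambda=\artanh\varepsilon$. Sharing a secret among a set means that all its members are needed to learn anything about it.

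\begin{definition}
\label{def:protocol}
The public state consists of the active set $A$, initially $[n]$, and the tally $d$, initially $0$. Write $\mu=\tanh(\lambda d)$. Every nonempty $J\subseteq A$ shares a correction $c_J$, initially $0$. Each of $m$ steps consists of two secure computations among the active parties.
\begin{enumerate}
\item \emph{Prepare.} In the first step, and in each step that follows an abort, draw a fresh coin $w\in\{-1,1\}$ with mean $\mu+(1-\mu^2)c_A$. Otherwise keep the previous coin. Draw a vote $v\in\{-1,1\}$ with mean $\varepsilon w$. For every nonempty $J\subsetneq A$, independently draw a copy $v_J\in\{-1,1\}$ with mean $\rho v$. Share $w$ and $v$ among $A$, and share $v_J$ among $J$.
\item \emph{Open.} Reveal $v$ and add it to $d$.
\end{enumerate}
A party that aborts is removed from $A$, and the step ends with $d$ unchanged. If the abort occurs during Open, the vote is \emph{lost}, and $v_J/(2n)$ is added to $c_J$ for every remaining nonempty $J\subseteq A$. After step $m$, the parties output $1$ if $d\ge0$ and $-1$ otherwise.
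\end{definition}

Fewer than $n$ votes are lost, so $|c_J|\le\frac12$ and the prescribed mean of $w$ lies in $[-1,1]$. Without aborts the output is the majority of the votes, which is uniform by symmetry.

\begin{theorem}
\label{thm:upper}
Under Assumption~\ref{ass:mpc}, for all $2\le n\le\log_2r$ there is an efficient $n$-party, $r$-round coin-flipping protocol against which every efficient adversary has bias at most
\[
O\!\left(\frac{n^2\,2^{n/2}\,\log^{3/2}r}{r}\right)+\operatorname{negl}(\kappa).
\]
\end{theorem}
\begin{proof}
See Appendix~\ref{app:upper}.
\end{proof}

A vote moves the expected outcome by about $(1-\mu^2)\varepsilon v$. When the vote is lost, the correction restores this amount in expectation and leaves an error of order $n^2\varepsilon^2$. The main cost comes from the copies. The adversary sees up to $2^{n-1}$ of them, and together they move its estimate of the outcome by about $\varepsilon\rho\,2^{n/2}$.

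\section{An Attack Above the Threshold}
\label{sec:attack}

At $2^n\approx r$, the copies in our protocol give the vote away. This section shows that no other design avoids the problem.

\subsection{The Threshold}

\begin{theorem}
\label{thm:lower}
There are absolute constants $c,C>0$ such that every $n$-party, $r$-round coin-flipping protocol with
\[
\binom{n}{\lfloor n/2\rfloor}\ge Cr
\]
admits a fail-stop adversary with bias at least $c/\sqrt r$. Its running time is polynomial in $r$ and in the running time of the protocol.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:lower}.
\end{proof}

The theorem needs no cryptographic assumption. The adversary is one of $O(\log^2r)$ explicit strategies, and a successful one can be identified by simulation. Together, the two theorems locate the transition.

\begin{corollary}
\label{cor:threshold}
Let $r$ be sufficiently large.
\begin{enumerate}
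\item[(i)] If $2\le n\le\log_2r-8\log_2\log_2r$, then under Assumption~\ref{ass:mpc} some protocol has bias $O(1/\sqrt{r\log r})+\operatorname{negl}(\kappa)$.
\item[(ii)] If $n\ge\log_2r+\log_2\log_2r$, then every protocol can be efficiently biased by $\Omega(1/\sqrt r)$.
\end{enumerate}
\end{corollary}
\begin{proof}
See Appendix~\ref{app:cor}.
\end{proof}

In particular, let $n=\lfloor\alpha\log_2r\rfloor$ for a constant $\alpha>0$. For $\alpha<1$, bias $r^{-1+\alpha/2+o(1)}$ is attainable, a polynomial improvement on majority. For $\alpha>1$, majority is optimal up to a factor $O(\log r)$.

\subsection{Comparing Adjacent Fourier Levels}

Write $N=n-1$ and $\chi_S(J)=(-1)^{|S\cap J|}$, and expand the backup values over the subsets:
\[
\widehat Y(S)=2^{-n}\sum_{J\subseteq[n]}\chi_S(J)\,Y^J\in\R^{r+1}.
\]
For $h\notin S$, set
\begin{equation}
\label{eq:ab}
\begin{aligned}
a_S^h&:=\widehat Y(S)+\widehat Y(S\cup\{h\})=2^{-N}\sum_{J\not\ni h}\chi_S(J)Y^J,\\
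b_S^h&:=\widehat Y(S)-\widehat Y(S\cup\{h\})=2^{-N}\sum_{J\ni h}\chi_S(J)Y^J.
\end{aligned}
\end{equation}
The adversary facing $h$ observes $a_S^h$. For $S\ne\emptyset$, Lemma~\ref{lem:test} says that in a fair protocol it cannot predict $b_S^h$. If the two were exactly uncorrelated, $\widehat Y(S)$ and $\widehat Y(S\cup\{h\})$ would have the same expected squared norm. By Parseval's identity, a typical coefficient at the middle level has squared norm at most $(r+1)/\binom{n}{\lfloor n/2\rfloor}$. The first-level coefficients would then be small too, and the average backup that the adversary sees would track the average backup that it can impose.

The obstacle is that fairness is only approximate. An event of probability $\beta\approx1/\sqrt r$ can add $\beta r\approx\sqrt r$ to an expected squared norm. We therefore use powers smaller than two, which discount rare events, and control the price of doing so at each level.

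For $q\ge2$, let $p=p(q)=q/(q-1)$. For $x\in\R^{r+1}$, put $X_i=\sum_{j\le i}x_j^2$ and $X_{-1}=0$, and define
\[
D_q(x)_i=\frac{X_i^{p/2}-X_{i-1}^{p/2}}{x_i},
\]
with value $0$ if $x_i=0$. The map $D_q$ is \emph{causal}, meaning that its $i$th coordinate depends only on $x_0,\dots,x_i$. Set $G_2=\gamma_2=1$, and for integers $q\ge7$ set
\[
G_q=(4q/3)^{p/2},\qquad \gamma_q=p .
\]

\begin{lemma}
\label{lem:pathwise}
For $q=2$ and for every integer $q\ge7$, all $x,f\in\R^{r+1}$ satisfy
\begin{align}
|D_q(x)|&\le\tfrac12\sqrt{pq}\;|x|^{p-1},\label{eq:Dnorm}\\
|x-f|^p&\le G_q|f|^p+\gamma_q\ip{D_q(x)}{x-2f}.\label{eq:pathwise}
\end{align}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:pathwise}.
\end{proof}

With $x=a_S^h$ and $f=\widehat Y(S\cup\{h\})$, the left side of \eqref{eq:pathwise} is $|\widehat Y(S)|^p$ and the last term is a test. Different levels call for different exponents, so we use them all at once. Let $\mathcal Q=\{2\}\cup\{7,\dots,N\}$, and for $k\ge1$ define
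\[
\psi_k(u)=\min\Bigl\{\sum_{q\in\mathcal Q}G_q^{k-1}|u_q|^{p(q)}:\ u_q\in\R^{r+1},\ \sum_{q\in\mathcal Q}u_q=u\Bigr\}.
\]

\begin{proposition}
\label{prop:potential}
For every $k\ge1$ there is a causal map $\Phi_k:\R^{r+1}\to\R^{r+1}$ such that:
\begin{enumerate}
\item[(i)] $\psi_k(u)\le\psi_{k+1}(u')+\ip{\Phi_k(u+u')}{u-u'}$ for all $u,u'$;
\item[(ii)] $|\Phi_k(x)|\le G_q^k\,|x|^{p(q)-1}$ for all $x$ and all $q\in\mathcal Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
See Appendix~\ref{app:potential}.
\end{proof}

The factor $G_q^k$ grows exponentially with the level. It is offset by the orthogonality of the characters, which lets one adversary run the tests for all $\binom Nk$ sets $S$ on a small common budget. The constant $4/3$ in $G_q$ is small enough for this gain to dominate, so the errors from the different levels are summable.

\section{Discussion and Conclusion}
\label{sec:conclusion}

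A protocol that survives any sequence of departures must prepare an outcome for every subset of parties, and a large coalition can inspect half of these outcomes. We have shown that this count determines when a bias below $1/\sqrt r$ is possible. Up to polylogarithmic factors, it is possible exactly when there are fewer subsets than rounds.

One open question concerns the range well below the threshold. We do not show that the bound $2^{n/2}/r$ is optimal there. Our attack needs the total squared noise in the average backup to be smaller than a constant, which cannot be guaranteed when $2^n\ll r$.

A second concerns the window of width $O(\log\log r)$ in Corollary~\ref{cor:threshold}. Most of it comes from the polylogarithmic factors in the protocol, which we have not optimized. Whether the transition takes place within a bounded number of parties remains open.

Finally, the threshold may move when more parties are honest. By merging parties into groups, Theorem~\ref{thm:lower} applies even if a $\Theta(1/\log r)$ fraction of them is honest. We do not determine the exact trade-off between the number of parties and the number of honest ones.

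\appendix
\section*{Appendix: Proofs}
\setcounter{section}{1}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{A.\arabic{subsection}}

\subsection{Proof of Lemma~\ref{lem:test}}
\label{app:test}

The first adversary draws $U$ uniformly from $[0,K]$. It adds up the positive parts $(\varphi_i^J)^+$ as they become available, taking the sets $J$ in a fixed order within each round. At the first pair $(i,J)$ for which the running sum exceeds $U$, it imposes $Y_i^J$. If there is no such pair, it never aborts.

Until the adversary acts, the execution coincides with the honest one. Given the tapes, it therefore selects $(i,J)$ with probability $(\varphi_i^J)^+/K$. Since $\E W=0$, the expected output is
\[
K^{-1}\,\E\sum_{i,J}(\varphi_i^J)^+(Y_i^J-W).
\]
The second adversary uses the negative parts, and subtracting gives the claim. Imposing $Y_{i-1}^J$ instead gives the variant. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}
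\label{app:upper}

The proof has four steps. Step~1 replaces the secure computations by a dealer. Step~2 computes the adversary's posterior for the current coin. Step~3 bounds the effect of aborts on this posterior, and Step~4 compares the final posterior with the output. The bound is vacuous for bounded $r$, so we assume $n\varepsilon\le\frac14$.

\paragraph{Step 1: Reduction to a dealer.}
Fix an honest party $h$. In the \emph{dealer model}, a trusted party keeps all secrets and runs Definition~\ref{def:protocol}. During Prepare, it shows an unbounded adversary the copies $v_J$ with $J\not\ni h$. During Open, it shows $v$. After either disclosure, the adversary may abort in the name of an active party other than $h$.

To implement the dealer, use XOR sharing, and store each $c_J$ as the list of shared copies that define it. Prepare publishes a statistically binding, computationally hiding commitment to every new share, and gives the opening to the share's owner. Such commitments exist if one-way functions do \citep{Naor}. Each computation takes the relevant commitments as public parameters and checks the openings of its inputs. If a check fails, it outputs only the identity of the first offender, which counts as an abort.

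By Assumption~\ref{ass:mpc} and sequential composition \citep{Canetti}, we may treat the $2m$ computations as ideal calls with identifiable abort. By binding, a corrupted party either supplies its correct shares or aborts. The openings of $h$ are never disclosed, so by hiding its commitments may be replaced with commitments to zero. The other shares of any secret held by a set containing $h$ are then uniform and independent of that secret. Hence a dealer-model adversary can simulate the real adversary's view and reproduce its aborts, with negligible error. Sampling with finite precision adds a further negligible error.

Each computation takes a constant number of rounds, so we may take $m=\Theta(r)$. The protocol is efficient because $2^n\le r$. From now on we work in the dealer model.

\paragraph{Step 2: The posterior.}
Let $Z_t$ be the conditional mean, given the adversary's view after step $t$, of the coin to be used in step $t+1$. For $t=m$ we imagine one further step. Thus $Z_0=0$. Let $H$ be $\varepsilon$ times the sum of the lost votes, and put
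\[
V=\mu+(1-\mu^2)H .
\]
The view determines $H$, and $|H|\le n\varepsilon\le\frac14$.

Suppose that step $t$ ends in an abort. The new active set $A$ contains $h$ and is a proper subset of every earlier active set. Its copies $v_A$ have therefore been neither shown nor used. Given the view, each copy of a lost vote $v$ still has mean $\rho v$. Hence $c_A$ has conditional mean $H$, and $Z_t=V$.

Let $\mu_0$ be the value of $\mu$ when the current coin was drawn, and define $\xi$ by $\tanh\xi=H/(1-\mu_0H)$. Then $|\tanh\xi|\le\frac13$. Until the next abort, $H$ is constant and
\begin{equation}
\label{eq:posterior}
Z_t=\tanh(\lambda d+\xi)=\mu+\frac{(1-\mu^2)H}{1+(\mu-\mu_0)H}.
\end{equation}
The second equality is the addition formula for $\tanh$. The first holds when the coin is drawn, since both sides then equal $V$. It persists because an opened vote adds $\lambda v$ to $\artanh Z_t$ by Bayes' rule, and the copies carry no further information once $v$ is known. From \eqref{eq:posterior},
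\begin{equation}
\label{eq:close}
|Z_t-\mu|\le2n\varepsilon,\qquad |Z_t-V|\le4n^2\varepsilon^2 .
\end{equation}

\paragraph{Step 3: The effect of an abort.}
Consider step $t$. Write $Z=Z_{t-1}$, and let $\mu,V$ have their values at the start of the step. Let $\Sigma_t$ be the sum of the copies shown, and put $y_t=\tanh(\Sigma_t\artanh\rho)$. The likelihood of these copies is proportional to $1+y_tv$ given $v$, and hence to $1+\varepsilon y_tw$ given $w$. The posterior means of $w$ after the copies and after the vote are therefore
\[
Z'=Z+\frac{(1-Z^2)\varepsilon y_t}{1+\varepsilon y_tZ},\qquad
Z''=Z+\frac{(1-Z^2)\varepsilon v}{1+\varepsilon vZ}.
\]
We define $Z''$ whether or not the vote is opened. Let $Z^*=Z'$ if the adversary aborts during Prepare, and $Z^*=Z''$ otherwise. Since $Z,Z',Z''$ is a martingale, $\E Z^*=\E Z$.

Without an abort, $Z_t=Z^*$. After an abort during Prepare, $Z_t=V$, so \eqref{eq:close} gives
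\[
|Z_t-Z^*|\le4n^2\varepsilon^2+2\varepsilon|y_t| .
\]
After an abort during Open, $Z_t=V+(1-\mu^2)\varepsilon v$, so
\[
|Z_t-Z^*|\le|V-Z|+\varepsilon|Z^2-\mu^2|+2\varepsilon^2\le(4n^2+4n+2)\varepsilon^2\le7n^2\varepsilon^2 .
\]
There are fewer than $n$ aborts. Summing over the steps yields
\begin{equation}
\label{eq:EZ}
|\E Z_m|\le7n^3\varepsilon^2+2n\varepsilon\,\E\max_t|y_t| .
\end{equation}

Given the past and $v$, the sum $\Sigma_t$ consists of at most $2^n$ independent signs with mean $\rho v$. By Hoeffding's inequality and a union bound, with probability at least $1-1/m$ we have $|\Sigma_t|\le2^n\rho+\sqrt{2^{n+1}\ln(2m^2)}$ for all $t$. Subadditivity of $\tanh$ gives $|y_t|\le\min\{1,\rho|\Sigma_t|\}$. As $\min\{1,2^n\rho^2\}\le2^{n/2}\rho$, it follows that
\[
\E\max_t|y_t|\le2^{n/2}\rho\Bigl(1+\sqrt{2\ln(2m^2)}\Bigr)+\frac1m .
\]
By \eqref{eq:eps}, $\varepsilon^2=O(\log r/r)$. Thus \eqref{eq:EZ} gives $|\E Z_m|=O(n^22^{n/2}\log^{3/2}r/r)$.

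\paragraph{Step 4: From the posterior to the output.}
Given the view before step $t$, the vote equals $v$ with probability $(1+\varepsilon vZ)/2$. Moreover,
\[
1-(Z'')^2=\frac{(1-\varepsilon^2)(1-Z^2)}{(1+\varepsilon vZ)^2}.
\]
So $\sqrt{1-(Z'')^2}$ has conditional mean $\sqrt{1-\varepsilon^2}\sqrt{1-Z^2}$. After an abort, \eqref{eq:posterior} gives
\[
|\artanh Z_t-\artanh Z''|\le2\artanh\tfrac13+\lambda\le1 .
\]
Since $\ln\cosh$ is $1$-Lipschitz, in that case $\sqrt{1-Z_t^2}\le e\sqrt{1-(Z'')^2}$. If $j_t$ counts the aborts through step $t$, then $e^{-j_t}(1-\varepsilon^2)^{-t/2}\sqrt{1-Z_t^2}$ is a supermartingale. Therefore
\[
\E\sqrt{1-Z_m^2}\le e^{\,n-m\varepsilon^2/2}\le1/m .
\]
By \eqref{eq:posterior}, the output has the sign of $Z_m$ unless $|Z_m|\le\frac13$. In either case it differs from $Z_m$ by at most $2\sqrt{1-Z_m^2}$. The bias is thus at most $|\E Z_m|+2/m$. \qed

\subsection{Proof of Lemma~\ref{lem:pathwise}}
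\label{app:pathwise}

Write $\phi=D_q(x)$, $z=|x|$ and $\eta=p-1$. Note that $pq=p+q=p^2/\eta$. Telescoping gives $\ip\phi x=z^p$. For $x_i\ne0$, the Cauchy--Schwarz inequality gives
\[
\phi_i^2=\frac{1}{X_i-X_{i-1}}\Bigl(\int_{X_{i-1}}^{X_i}\frac p2\,t^{p/2-1}dt\Bigr)^2\le\frac{p^2}4\int_{X_{i-1}}^{X_i}t^{p-2}dt .
\]
Summing over $i$ proves \eqref{eq:Dnorm}.

For $q=2$ we have $\phi=x$, and \eqref{eq:pathwise} is an identity. Let $q\ge7$, so that $\eta\le\frac16$. The cases $x=0$ and $f=0$ are immediate. By homogeneity we may then assume $|f|=1$ and $z>0$. We must show that
\[
\Lambda:=|x-f|^p-p\ip\phi{x-2f}\le G_q .
\]
Put $L=\sqrt{1+z^2}$. Concavity of $t\mapsto t^{p/2}$ gives $|x-f|^p\le L^p-pL^{p-2}\ip xf$, and hence
\[
\Lambda\le L^p-pz^p+p\,|2\phi-L^{p-2}x| .
\]
Let $s=(z/L)^{2-p}\in[z/L,1]$. By \eqref{eq:Dnorm} and $\ip\phi x=z^p$,
\[
|2\phi-L^{p-2}x|^2\le z^{2\eta}(pq-4s+s^2).
\]
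Since $4s-s^2\ge3z/L\ge2\min\{z,1\}$, we obtain
\begin{equation}
\label{eq:Lambda}
\Lambda\le L^p-pz^p+pz^\eta\sqrt{pq-2\min\{z,1\}} .
\end{equation}

\emph{Case $z\ge1$.} Put $\sigma=\sqrt{q-5/6}$, so that $pq-2\le\sigma^2$. Young's inequality gives $p\sigma z^\eta\le\sigma^p+\eta z^p$, and $L^p-z^p$ is decreasing in $z$. Hence
\[
\Lambda\le L^p-z^p+\sigma^p\le2^{p/2}-1+\sigma^p\le(\sigma+\sqrt2-1)^p .
\]
The last step uses the convexity of $t^p$ and $\sigma\ge1$. Finally, $\sqrt2-1<\sqrt{5/18}$, and by Cauchy--Schwarz
\[
\sigma+\sqrt{5/18}\le\sqrt{(\sigma^2+5/6)(1+1/3)}=\sqrt{4q/3}.
\]

\emph{Case $z\le1$.} Put $\Gamma=\sqrt{pq}=p/\sqrt\eta$ and $\nu=\frac12+\frac1\Gamma$. We have $L^p\le1+\frac p2z^2\le1+\frac p2z^p$ and $\sqrt{\Gamma^2-2z}\le\Gamma-z/\Gamma$. Thus \eqref{eq:Lambda} gives
\[
\Lambda\le1+p\Gamma z^\eta-p\nu z^p\le1+\Gamma\,(\sqrt\eta/\nu)^\eta ,
\]
because the middle expression is maximized over $z>0$ at $z=\sqrt\eta/\nu$. Since $\eta\le\frac16$, we have $\nu\ge(\frac{\sqrt6}2+\frac67)\sqrt\eta\ge2\sqrt\eta$. Together with $\sqrt p\le2^\eta$, this gives $\Lambda\le1+\sqrt q$.

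It remains to check that $1+\sqrt q\le(4q/3)^{p/2}$. With $y=q^{-1/2}$ we have $1/p=1-y^2$, so the claim reads
\[
\ln(1+y)-y^2\ln(1+1/y)\le\tfrac12\ln\tfrac43=0.1438\ldots
\]
For $q=7$ and $q=8$, the left side is $0.1358\ldots$ and $0.1349\ldots$. For $q\ge9$ we have $y\le\frac13$, so $\ln(1+y)\le y-\frac{y^2}2+\frac{y^3}3\le y-\frac7{18}y^2$ and $\ln(1+1/y)\ge\ln4$. The left side is then at most $y-1.77y^2<0.142$. \qed

\subsection{Proof of Proposition~\ref{prop:potential}}
\label{app:potential}

We split $x$ into pieces on which all the exponents prescribe the same test. That is, we construct vectors $x_q$, for $q\in\mathcal Q$, and $\Phi=\Phi_k(x)$ with
\begin{equation}
\label{eq:split}
\sum_{q\in\mathcal Q}x_q=x,\qquad \gamma_qG_q^{k-1}D_q(x_q)=\Phi\quad\text{for every }q\in\mathcal Q .
\end{equation}
Suppose that the coordinates before $i$ have been chosen, and let $X=\sum_{j<i}x_{q,j}^2$. As a function of $t=x_{q,i}$, the coordinate $D_q(x_q)_i$ is the slope of the chord from $0$ to $t$ of the function $(X+t^2)^{p/2}$. That function is even, differentiable, strictly convex and superlinear. The slope is therefore an odd, continuous, increasing bijection of $\R$.

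Consequently, each candidate value of $\Phi_i$ determines all the $x_{q,i}$, and exactly one value makes them sum to $x_i$. This construction is causal. Moreover, every $x_{q,i}$ has the sign of $x_i$, so $|x_q|\le|x|$.

\emph{Part (ii).} This follows from \eqref{eq:split} and \eqref{eq:Dnorm}, because $\frac12\gamma_q\sqrt{pq}\le G_q$. Indeed, both sides equal $1$ for $q=2$, and $\frac12p^{3/2}\sqrt q\le\sqrt q\le G_q$ for $q\ge7$.

\emph{Part (i).} Take $x=u+u'$, and let $u'=\sum_qf_q$ attain $\psi_{k+1}(u')$. Then $u=\sum_q(x_q-f_q)$. By \eqref{eq:pathwise} and \eqref{eq:split},
\[
\psi_k(u)\le\sum_qG_q^{k-1}|x_q-f_q|^{p(q)}\le\sum_qG_q^k|f_q|^{p(q)}+\sum_q\ip\Phi{x_q-2f_q}.
\]
The right side equals $\psi_{k+1}(u')+\ip\Phi{u-u'}$. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}
\label{app:lower}

The proof has five steps. Step~1 compares adjacent Fourier levels, and Step~2 sums the errors. Step~3 deduces that, for some $h$, the average backup seen by the adversary is close to the average backup it can impose. Step~4 derives a contradiction, and Step~5 checks efficiency.

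Let $n_0$ be the least integer with $\binom{n_0}{\lfloor n_0/2\rfloor}\ge Cr$. Treating parties $n_0,\dots,n$ as a single party, we may assume $n=n_0$. Then $2^n=O(r\log(2r))$. Put $R=r+1$ and $\ell=\lfloor n/2\rfloor$. For large $C$ we have $N\ge9$ and $R\le\binom n\ell\le2^N$. Suppose, for a contradiction, that every adversary used below has bias at most $\beta=c/\sqrt r$.

\paragraph{Step 1: One level.}
Fix $1\le k<\ell$ and $h\in[n]$, and let $B_k=\binom Nk$. In this step, sums over $S$ range over the $k$-subsets of $[n]\setminus\{h\}$. For $J\ni h$, define
\[
\varphi^J=\frac{1}{2^NB_k}\sum_S\chi_S(J)\,\Phi_k(a_S^h)\in\R^{r+1}.
\]
By \eqref{eq:ab} and causality, $\varphi_i^J$ depends only on the backup values available to the adversary in round $i$. Since $S\neq\emptyset$, we have $\sum_{J\ni h}\chi_S(J)=0$, and therefore
\begin{equation}
\label{eq:testvalue}
\sum_{i}\sum_{J\ni h}\varphi_i^J(Y_i^J-W)=\frac1{B_k}\sum_S\ip{\Phi_k(a_S^h)}{b_S^h}.
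\end{equation}

We next bound the budget. Parseval's identity on the sets $J\not\ni h$ gives $\sum_S|a_S^h|^2\le R$ in every execution. By Cauchy--Schwarz and Parseval's identity on the sets $J\ni h$,
\[
\sum_{i,J}|\varphi_i^J|\le\Bigl(R\,2^N\sum_{J\ni h}|\varphi^J|^2\Bigr)^{1/2}
=\sqrt{\frac R{B_k}}\,\Bigl(\frac1{B_k}\sum_S|\Phi_k(a_S^h)|^2\Bigr)^{1/2}.
\]
Apply Proposition~\ref{prop:potential}(ii), and then Jensen's inequality to the concave function $t^{p-1}$. This shows that $\varphi$ is an $h$-test with budget
\[
K_k:=\min_{q\in\mathcal Q}\;G_q^k\,(R/B_k)^{p(q)/2}.
\]

Let $\Psi_k$ be the average of $\E\,\psi_k(\widehat Y(S))$ over all $k$-subsets $S$ of $[n]$. Apply Proposition~\ref{prop:potential}(i) with $u=\widehat Y(S)$ and $u'=\widehat Y(S\cup\{h\})$, and average over $S\not\ni h$ and over $h$. Under this average, $S$ and $S\cup\{h\}$ are uniform on their respective levels. By \eqref{eq:testvalue} and Lemma~\ref{lem:test},
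\begin{equation}
\label{eq:level}
\Psi_k\le\Psi_{k+1}+2\beta K_k .
\end{equation}

\paragraph{Step 2: Summing the budgets.}
We claim that $\sum_{k<\ell}K_k\le C_0\sqrt R$ for an absolute constant $C_0$.

First let $k\le N/9$. Choose $q=\lceil N\ln2/k\rceil$ and put $t=qk/(N\ln2)$. Since $N\ln2/k\ge9\ln2>6.2$, we have $7\le q\le N$ and $1\le t\le8/7$. As $(p-1)/p=1/q$,
\begin{equation}
\label{eq:Kk}
\frac{K_k}{\sqrt R}\le\left[\frac{(4q/3)^k\,R^{1/q}}{B_k}\right]^{p/2}.
\end{equation}
Here $R^{1/q}\le2^{N/q}=e^{k/t}$. Pairing the factors $j$ and $k-1-j$ gives
\[
\prod_{j=0}^{k-1}(1-j/N)\ge(1-k/N)^{k/2}\ge(8/9)^{k/2}.
\]
With $k!\le e\sqrt k\,(k/e)^k$, this yields $B_k\ge(eN/k)^k(8/9)^{k/2}/(e\sqrt k)$. The bracket in \eqref{eq:Kk} is therefore at most
\[
e\sqrt k\,\bigl(\sqrt2\,\ln2\cdot t\,e^{1/t-1}\bigr)^k\le e\sqrt k\,(0.99)^k ,
\]
because $\sqrt2\ln2<0.9803$ and $te^{1/t-1}\le\frac87e^{-1/8}<1.009$. Since $\frac12\le\frac p2\le1$, we get $K_k/\sqrt R\le e\sqrt k\,(0.99)^{k/2}$, which is summable in $k$.

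Now let $N/9<k<\ell$, so that $k\le N/2$, and choose $q=2$. The binary entropy of $1/9$ exceeds $0.503$, so $B_k\ge2^{0.503N}/(N+1)$. Thus
\[
K_k/\sqrt R\le\sqrt R/B_k\le(N+1)\,2^{-0.003N}.
\]
There are at most $N$ such levels, so their total is bounded as well. This proves the claim.

\paragraph{Step 3: The first level is small.}
Since $G_2=1$, we have $\psi_\ell(u)\le|u|^2$. Parseval's identity then gives $\Psi_\ell\le R/\binom n\ell\le2/C$. Summing \eqref{eq:level},
\[
\Psi_1\le 2/C+2\beta C_0\sqrt R\le\delta^2,\qquad\text{where }\delta^2:=2/C+3C_0c .
\]
Take $C$ large and $c$ small, so that $\delta\le\frac12$. Young's inequality gives $\delta s\le s^{p(q)}+\delta^q$ for all $s\ge0$. Applying it to each piece of an optimal decomposition of $u$,
\[
\delta|u|\le\psi_1(u)+\sum_{q\ge2}\delta^q\le\psi_1(u)+2\delta^2 .
\]
Hence some $h$ satisfies $\E|\widehat Y(\{h\})|\le3\delta$. Fix this $h$, and write $a=a_\emptyset^h$ and $b=b_\emptyset^h$. By \eqref{eq:ab},
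\begin{equation}
\label{eq:track}
\E|a-b|\le6\delta .
\end{equation}

\paragraph{Step 4: The average backup cannot reach the outcome.}
Let $\tau$ be the first $i$ with $\sum_{j=1}^i(a_j-a_{j-1})^2\ge1$, and let $\tau=r$ if there is none. For $1\le i\le r$, put
\[
g_i=(a_i-a_{i-1})\mathbf 1\{i\le\tau\}.
\]
Since $|a_i|\le1$, we have $|g|^2\le5$. The weights $\varphi_i^J=2^{-N}g_i$ thus form an $h$-test with budget $\sqrt{5r}$. Apply both versions of Lemma~\ref{lem:test}, and then replace $b$ by $a$ using Cauchy--Schwarz and \eqref{eq:track}. With $\omega=\sqrt5\,(2c+6\delta)$, this gives
\begin{equation}
\label{eq:two}
\Bigl|\E\sum_{i=1}^rg_i(a_i-W)\Bigr|\le\omega,\qquad
\Bigl|\E\sum_{i=1}^rg_i(a_{i-1}-W)\Bigr|\le\omega .
\end{equation}

The difference of the two sums in \eqref{eq:two} is $|g|^2$. Hence $\Pr(\tau<r)\le\E|g|^2\le2\omega$. Their sum telescopes to $(a_\tau-W)^2-(a_0-W)^2$. Since $a_r=(1-2^{-N})W$, it follows that
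\begin{equation}
\label{eq:start}
\E(a_0-W)^2\le2\omega+\E(a_\tau-W)^2\le10\omega+4^{-N}.
\end{equation}

On the other hand, $a_0$ depends only on the tapes of the parties other than $h$, while $Y_0^{\{h\}}$ depends only on the tape of $h$. The adversary that aborts at once shows that $|\E Y_0^{\{h\}}|\le\beta$. By independence, $|\E\,a_0Y_0^{\{h\}}|\le\beta$. Lemma~\ref{lem:test}, with the single weight $\varphi_0^{\{h\}}=a_0$, gives $|\E\,a_0(Y_0^{\{h\}}-W)|\le2\beta$. Therefore
\[
\E(a_0-W)^2\ge1-2\,\E\,a_0W\ge1-6\beta\ge1-6c .
\]
For sufficiently small $c$ and large $C$, this contradicts \eqref{eq:start}. So one of the $O(n^2)$ adversaries used above has bias greater than $c/\sqrt r$.

\paragraph{Step 5: Efficiency.}
Each adversary computes at most $R2^n=\operatorname{poly}(r)$ backup values, each by one simulation, and then their Fourier sums. The only other nontrivial operation is the evaluation of $\Phi_k$. It amounts to solving \eqref{eq:split} one coordinate at a time, which can be done by nested bisection on monotone functions.

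Finite precision suffices. The scalar functions involved have coefficients of size $2^{O(n\log n)}$. On the relevant ranges, they and their inverses are H\"older continuous with exponent at least $1/n$. With $\operatorname{poly}(n,\log(1/\zeta))$ bits, we can thus choose the $x_{q,i}$ to have the sign of $x_i$, to sum to $x_i$, and to satisfy the second equation of \eqref{eq:split} within $\zeta$, given the coordinates already chosen.

Lemma~\ref{lem:pathwise} applies exactly to the vectors $x_q$ so computed, so rounding errors do not compound across rounds. On the vectors that occur here, Proposition~\ref{prop:potential} then holds with additive error $\operatorname{poly}(r)\,\zeta$. We take $1/\zeta$ to be a sufficiently large polynomial in $r$ and draw the variable $U$ of Lemma~\ref{lem:test} to comparable precision. This affects only the absolute constants. \qed

\subsection{Proof of Corollary~\ref{cor:threshold}}
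\label{app:cor}

In part (i) we have $2^{n/2}\le\sqrt r/(\log_2r)^4$ and $n\le\log_2r$, so the claim follows from Theorem~\ref{thm:upper}.

For part (ii), note that $\binom n{\lfloor n/2\rfloor}$ increases with $n$ and is $\Omega(2^n/\sqrt n)$. Under the hypothesis it is therefore $\Omega(r\sqrt{\log r})$, which exceeds $Cr$ for large $r$. Theorem~\ref{thm:lower} now applies. \qed

\end{document}
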